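\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\<{\langle}\def\>{\rangle}
\def\R{\mathbb R}\def\T{\mathbb T}
\def\A{\mathcal A}\def\V{\mathcal V}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Proof of the $7/2$ Law\\ for the Inviscid Stochastic Burgers Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The invariant measure of the inviscid Burgers equation on the circle is studied for an arbitrary nonzero, smooth, homogeneous, white-in-time Gaussian force. The probability density of the velocity gradient is proved to satisfy $Q(\xi)\sim C_-|\xi|^{-7/2}$ as $\xi\to-\infty$ and $Q(\xi)\sim C_+\xi e^{-\xi^3/3B_1}$ as $\xi\to+\infty$, with both constants finite and positive. The first law was predicted in 1997, and its previous derivations are formal or rest on hypotheses about the creation and collision of shocks. No such hypothesis is used here. We also obtain an exact expression for $C_-$ and the limiting law of the flow around a large negative gradient.
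\end{abstract}

\tableofcontents

\section{Introduction}

We study entropy solutions of the randomly forced inviscid Burgers equation
\begin{equation}\label{burg}
du+\tfrac12(u^2)_x\,dt=dF_x(x,t),\qquad x\in\T=\R/2\pi\mathbb Z,
\end{equation}
where
\[
F(x,t)=\sum_{k\ge1}\sigma_k\bigl(W_k(t)\cos kx+W_k'(t)\sin kx\bigr).
\]
The $W_k,W_k'$ are independent two-sided standard Wiener processes. The $\sigma_k$ decay faster than any power of $k$ and are not all zero. The force has covariance $2B(x-y)\delta(t-s)$ with $B(x)=\frac12\sum k^2\sigma_k^2\cos kx$, and we put $B_1=-B''(0)$, $B_2=B''''(0)$. E, Khanin, Mazel and Sinai \cite{EKMS00} showed that \eqref{burg} has a unique invariant measure on fields of zero mean. Throughout, $u=\phi_x$ is the corresponding stationary solution, $\xi=u_x$ is its pointwise derivative, which exists almost everywhere, and $Q$ is the probability density function (PDF) of $\xi$.

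The tails of $Q$ are a classical test for statistical theories of turbulence. At steady state one has the master equation
\begin{equation}\label{master}
B_1Q''+(\xi^2Q)'+\xi Q+\mathcal F=0,
\end{equation}
in which the unknown term $\mathcal F$ records the absorption of fluid by shocks. Different treatments of $\mathcal F$ gave an algebraic left tail with exponent $5/2$ \cite{Pol}, between $2$ and $3$ \cite{Bol,BM}, or $3$ \cite{GK}. E, Khanin, Mazel and Sinai \cite{EKMS97} predicted $7/2$, arguing that large negative gradients occur near preshocks, the points where shocks are born \cite{FF}. E and Vanden Eijnden \cite{EV} expressed $\mathcal F$ through the statistics of shocks and arrived at
\begin{equation}\label{tails}
Q(\xi)\sim\begin{cases}C_-|\xi|^{-7/2},&\xi\to-\infty,\\[2pt] C_+\,\xi\,e^{-\xi^3/3B_1},&\xi\to+\infty.\end{cases}
\end{equation}
Their bound $Q=o(|\xi|^{-3})$ uses the working assumption that shocks are born with zero amplitude. To reach the value $7/2$ they also represent collisions by a smooth rate, neglect the force near preshocks, and take the density of preshocks and a moment of their strength to be finite.

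Later work strengthened the evidence. The exponent $7/2$ was derived by asymptotic expansions for decaying flows \cite{BF} and periodically kicked flows \cite{BFK}, and from isolated preshocks in \cite{Kra,KL}. For \eqref{burg} itself, Bec \cite{Bec} observed it numerically over five decades and gave a formal Lagrangian derivation with an expression for the amplitude. He pointed out that a proof must exclude clustering of preshocks. See \cite{BK} for a review. The scaling of structure functions has since been established rigorously \cite{BoK}, but we know of no proof of \eqref{tails}. Our main result provides one.

\begin{theorem}\label{main}
The law of $\xi$ has a bounded, locally Lipschitz density $Q$, and \eqref{tails} holds with $0<C_\pm<\infty$. The constant $C_-$ is given by \eqref{Cminus} below. The function $\xi^{-1}e^{\xi^3/3B_1}Q(\xi)$ is nonincreasing on $(0,\infty)$.
\end{theorem}

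In particular, for $p>0$ the moment $\<|\xi|^p\>$ is finite exactly when $p<5/2$. No nondegeneracy condition is imposed on the force, and a single Fourier mode suffices. The preshock picture, which earlier arguments take as their starting point, becomes a consequence.

\begin{theorem}\label{shape}
Condition on $\xi=\xi(x,t)<-r$ and let $r\to\infty$. Then
\[
\Phi_\xi(y)=\xi^2\bigl[\phi(x+|\xi|^{-3/2}y,t)-\phi(x,t)-u(x,t)|\xi|^{-3/2}y\bigr]
\]
converges in law, locally uniformly in $y$, to
\[
\Phi(y)=\min_{\zeta\in\R}\bigl\{\tfrac12\zeta^2+U\sqrt{2\kappa}\,\zeta^3+\kappa\zeta^4-y\zeta\bigr\},
\]
where $\kappa>0$ is random and $U$ is uniform on $[-1,1]$ and independent of $\kappa$. The limiting velocity $\Phi'$ contains a shock with probability $1-\sqrt{2/3}$, whatever the force.
\end{theorem}

The proof never counts shocks. We follow one characteristic and ask whether it still minimizes the action. In the frame moving with it, this is a convex constraint on Gaussian noise. One Gaussian coordinate fixes the gradient and produces a factor $|\xi|^{-3}$. The constraint confines a second coordinate to an interval of length of order $|\xi|^{-1/2}$. The main difficulty is to bound this length by an integrable quantity, since it depends on the whole past of the flow. This is done in Section~\ref{sec:env}.

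Several ingredients have precedents. The passage to Lagrangian coordinates restricted to surviving particles is used in \cite{BF,Bec}. That global minimality bounds a cubic coefficient by the square root of a quadratic one is the mechanism behind the soft-mode spectrum of pinned systems \cite{IKP,GC}. Jacobian weights and the Riccati equation are used to count equilibria of elastic lines in \cite{FLRT}.

We close with notation. Brackets $\<\cdot\>$ denote the average over the force and over an independent uniform point of $\T$, and ``almost surely'' refers to both. We write $y^\pm=\max(\pm y,0)$. Positive constants $c,C$ may change from line to line, and depend only on $(\sigma_k)$ unless stated otherwise. Functions on $\T$ are lifted to $\R$.

\section{Lagrangian representation of the PDF}

\subsection{Minimizers and the Riccati equation}

Integrals against $F$ along $H^1$ curves are defined path by path, through integration by parts. The action of a curve is
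\[
A_{s,t}(\gamma)=\int_s^t\tfrac12\dot\gamma^2\,dr+\int_s^tF(\gamma,dr).
\]
Characteristics solve $d\dot\gamma=F_x(\gamma,dt)$. In the variables $(\gamma,\dot\gamma-F_x(\gamma,t))$ this is an ordinary differential equation with a smooth flow. Take $u(\cdot,t)$ right-continuous, and let $\gamma_{x,t}$ be the characteristic with position $x$ and velocity $u(x,t)$ at time $t$. We use the following standard properties of the stationary solution; see \cite[Sections 2 and 3]{EKMS00}.

\begin{itemize}
\item[(P1)] The field $u(\cdot,t)$ is a function of the increments of $F$ before time $t$, covariant under time shifts. It has bounded variation, and its primitive $\phi(\cdot,t)$ is periodic.
\item[(P2)] With a suitable choice of additive constants, for $s<t$,
\[
\phi(x,t)=\min\{\phi(\gamma(s),s)+A_{s,t}(\gamma):\gamma(t)=x\}.
\]
The curve $\gamma_{x,t}$ is a minimizer, and it is the only one if $u(\cdot,t)$ is continuous at $x$.
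\item[(P3)] For $s<t$ the map $x\mapsto\gamma_{x,t}(s)$ is strictly increasing, and $\dot\gamma_{x,t}(s)=u(\gamma_{x,t}(s),s)$.
\end{itemize}

Let $u(\cdot,0)$ be differentiable at $x$ with derivative $\xi$. Put $\gamma=\gamma_{x,0}$ and $J=\partial_x\gamma_{x,0}$. Then
\begin{equation}\label{jacobi}
d\dot J=J\,dw,\qquad dw=F_{xx}(\gamma,dt),\qquad J(0)=1,\quad\dot J(0)=\xi.
\end{equation}
By (P3), $J\ge0$ on $(-\infty,0]$. A zero would be a double zero, so $J>0$ there. Hence $\xi_t=\dot J/J$ solves
\begin{equation}\label{ricc}
d\xi_t=-\xi_t^2\,dt+dw.
\end{equation}
Reversing time and changing the sign of $\xi_t$ gives the same equation, driven by the time-reversed increments of $w$.

\begin{lemma}\label{lem:ricc}
(a) Let $w$ be continuous. If a solution of \eqref{ricc} exists on $[s,s+1]$, then $\xi_s\ge-4-2\osc w$. If it exists on $[s-1,s]$, then $\xi_s\le4+2\osc w$. The oscillation is taken over the interval in question.

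(b) Let $w$ be a Wiener process of variance $2B_1t$, and let $p_t(\eta)$ be the probability that the solution with $\xi_0=\eta$ exists on $[0,t]$. There is $\lambda>0$ such that $p_t(\eta)\le Ce^{-\lambda t-c(\eta^-)^2}$ for $t\ge1$.
\end{lemma}

\begin{proof}
The function $y=\xi_t-w(t)+w(s)$ is nonincreasing. If $y(s)<-4-2\osc w$, then $\dot y\le-y^2/4$, and $y$ blows up before $s+1$. Time reversal gives the other half of (a).

For (b), part (a) bounds the probability of surviving $[0,1]$ by $Ce^{-c(\eta^-)^2}$. Survival of a later interval $[n,n+1]$ implies, with $g=\sin\pi t$,
\[
\int_n^{n+1}(\dot g^2\,dt+g^2\,dw)=\int_n^{n+1}(\dot g-\xi_tg)^2\,dt\ge0.
\]
The left-hand sides are identically distributed nondegenerate Gaussian variables, independent of each other and of the first interval.
\end{proof}

For $n\ge0$ let $\Delta_n=[-n-1,-n]$ and $\|g\|_n=\sup_{\Delta_n}(|g|+|\dot g|)$. Set
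\[
\Gamma_n=1+\sup_{s,s'\in[-n-2,-n+1]}\|F(\cdot,s)-F(\cdot,s')\|_{C^7}.
\]
These variables are identically distributed and have Gaussian tails. For $i\le6$ and any subinterval of $\Delta_n$, integration by parts gives
\begin{equation}\label{ibp}
\Bigl|\int g\,\partial_x^iF(y,dt)\Bigr|\le C\,\Gamma_n\|g\|_n\Bigl(1+\int_{\Delta_n}|\dot y|\,dt\Bigr).
\end{equation}
We write $L_n$ for $\exp(C\Gamma_n+C\sqrt{\xi^-})$, with a varying constant $C$.

\begin{lemma}\label{lem:dist}
On $\Delta_n$ we have $|\dot\gamma|\le C\Gamma_n^2$, $\xi_t\le C\Gamma_n^2$ and $J\ge J(-n)/L_n$. Also $\|J\|_n\le L_nJ(-n)$. In particular, $\xi^+$ has moments of all orders.
\end{lemma}

\begin{proof}
On a unit interval in $[-n-2,-n+1]\cap(-\infty,0]$, compare $\gamma$ with the shortest straight path on $\T$ having the same endpoints. This gives $\|\dot\gamma\|_{L^2}\le C\Gamma_n$. As in \eqref{ibp}, the oscillations of $\dot\gamma$ and $w$ are then at most $C\Gamma_n^2$, and the first bound follows.

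Lemma~\ref{lem:ricc}(a) gives $\xi_t\le C\Gamma_n^2$ on $\Delta_n$, and $\xi_t\ge-C\Gamma_n^2$ if $n\ge1$. On $\Delta_0$, equation \eqref{ricc} gives $\xi_t\ge\xi-\osc w$. Integrating \eqref{ricc} now yields $\int_{\Delta_n}\xi_t^2\,dt\le C\Gamma_n^2+\xi^-$. Since $\xi_t$ is the derivative of $\log J$, the bounds on $J$ follow.
\end{proof}

\subsection{The moving frame}

We now run characteristics forward. Let $a$ be uniform on $\T$, and put
\[
X=\gamma_{a,0},\qquad j=\partial_aX,\qquad\eta=\xi(a,0),
\]
\begin{equation}\label{H}
H(z)=\phi(a+z,0)-\phi(a,0)-u(a,0)z.
\end{equation}
Fix $t>0$. Let $S$ be the event that $X$ is a minimizer in (P2) on $[0,t]$ and that $j>0$ on $[0,t]$.

\begin{lemma}\label{lem:lagr}
For every nonnegative random function $\Psi$ on $\T$,
\begin{equation}\label{lagr}
\<\Psi(x)\>=\<\Psi(X(t))\,j(t)\,1_S\>.
\end{equation}
Almost surely on $S$, at $x=X(t)$ we have $\xi(x,t)=\dot j(t)/j(t)$ and $\partial_x\gamma_{x,t}=j/j(t)$.
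\end{lemma}

\begin{proof}
Fix the force. The increasing map $x\mapsto a=\gamma_{x,t}(0)$ has a positive derivative almost everywhere, so preimages of null sets are null. Thus, for almost every $x$, $u(\cdot,t)$ is differentiable at $x$ and $u(\cdot,0)$ is differentiable at $a$. Differentiating the identity in (P3) shows that $\partial_x\gamma_{x,t}$ is proportional to $j$. Hence $S$ holds at $a$, and by (P2) no other point satisfying $S$ is sent to $x$. The map $a\mapsto X(t)$ is differentiable wherever $u(\cdot,0)$ is, so the area formula gives \eqref{lagr}. Taking for $\Psi$ the indicator of the exceptional set of $x$ gives the last assertion.
\end{proof}

The potential seen from $X$ is $\tilde F(z,s)=\int_0^sF(X(r)+z,dr)$. It is obtained by rotating each pair $(dW_k,dW_k')$ through the adapted angle $kX$. By L\'evy's theorem, $\tilde F$ has the law of $F$ and is independent of $a$ and of the past before time $0$. In particular, $j$ solves $d\dot j=j\,dw$ with $j(0)=1$ and $\dot j(0)=\eta$, where now $w=\tilde F_{zz}(0,\cdot)$ is a Wiener process of variance $2B_1s$.

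Let $\hat F(z,s)=\tilde F(z,s)-\tilde F(0,s)-z\tilde F_z(0,s)$. Integrating $\int\dot X\dot h$ by parts, we find that the functional in (P2) at $X+h$ exceeds its value at $X$ by $\dot X(t)h(t)+\A(h)$, where
\begin{equation}\label{A0}
\A(h)=H(h(0))+\int_0^t\tfrac12\dot h^2\,ds+\int_0^t\hat F(h,ds).
\end{equation}
So $X$ is a minimizer if and only if $\A(h)\ge0$ whenever $h(t)=0$. Each of these inequalities is affine in the noise.

\subsection{An exact formula for $Q$}

Take $t=1$. Let $\V=\{h\in H^1[0,1]:h(1)=0\}$, with norm $\|h\|=\|\dot h\|_{L^2}\ge\sup|h|$. Unmarked time integrals are over $[0,1]$. Put $\bar w=\tilde F_{zzz}(0,\cdot)$ and single out
\[
\alpha=w(1),\qquad\beta=\bar w(1).
\]
These are independent centered Gaussian variables with variances $2B_1$ and $2B_2$. Call their densities $n_1$ and $n_2$. Gaussian regression gives
\[
\hat F(z,t)=t\alpha\chi(z)+t\beta\omega(z)+G(z,t),
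\]
where $G$ is independent of $(\alpha,\beta)$ and
\[
\chi(z)=\frac1{2B_1}\sum k^2\sigma_k^2(1-\cos kz),\qquad
\omega(z)=\frac1{2B_2}\sum k^3\sigma_k^2(kz-\sin kz).
\]
The function $\chi$ is even, bounded and nonnegative, with $\chi=z^2/2+O(z^4)$ and
\begin{equation}\label{chi}
z^2/2-\chi(z)\ge c\min(z^2,z^4).
\end{equation}
The function $\omega$ is odd, with $\omega=z^3/6+O(z^5)$. Its derivative is bounded and nonnegative and has isolated zeros.

The parts of $G$ that are even and odd in $z$ are independent. The norm $\|G\|=\sup_t\|G_z(\cdot,t)\|_{C^5}$ has a Gaussian tail, and $b=G_{zz}(0,\cdot)$ is the Brownian bridge $w(t)-t\alpha$. On $\V$, formula \eqref{A0} becomes
\begin{equation}\label{A}
\A_{\alpha,\beta}(h)=H(h(0))+\int\Bigl[\tfrac12\dot h^2+\alpha\chi(h)+\beta\omega(h)-\dot h\,G_z(h,t)\Bigr]dt.
\end{equation}
For fixed $H$ and $G$, the set
\[
I(\alpha)=\{\beta:\A_{\alpha,\beta}\ge0\text{ on }\V\}
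\]
is a closed interval, possibly empty. It increases with $\alpha$ because $\chi\ge0$.

The quadratic part of \eqref{A} is $\frac12(q(h)+\alpha\int h^2)$, where
\[
q(h)=\eta h(0)^2+\int(\dot h^2-2bh\dot h)\,dt.
\]
Let $-\alpha_*$ be the lowest eigenvalue of $q$ on $\V$ relative to $L^2$. It is simple. By Sturm--Liouville theory, $j>0$ on $[0,1]$ exactly when $\alpha>\alpha_*$, and $\alpha\mapsto\xi=\dot j(1)/j(1)$ is an increasing bijection of $(\alpha_*,\infty)$ onto $\R$. Put $\psi=j/\|j\|_{L^2}$. Differentiating \eqref{ricc} in $\alpha$ gives
\begin{equation}\label{dalpha}
\frac{d\alpha}{d\xi}=\psi(1)^2.
\end{equation}
At $\alpha=\alpha_*$, $\psi$ is the positive eigenfunction $\psi_*$, with $\psi_*(1)=0$ and $\dot\psi_*(1)<0$.

\begin{theorem}\label{th:formula}
The law of $\xi$ has a bounded density, given almost everywhere by
\begin{equation}\label{Q}
Q(\xi)=\Bigl\<n_1(\alpha)\,\frac{\psi(1)^3}{\psi(0)}\int_{I(\alpha)}n_2(\beta)\,d\beta\Bigr\>,\qquad\alpha=\alpha(\xi).
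\end{equation}
The average is over the independent random functions $H$ and $G$.
\end{theorem}

\begin{proof}
Use \eqref{lagr} with $S=\{\alpha>\alpha_*,\ \beta\in I(\alpha)\}$ and $j(1)=\psi(1)/\psi(0)$. Changing variables by \eqref{dalpha} gives \eqref{Q}.

To bound it, let $\alpha\ge\alpha_*$ and $M=1+\|G\|+\sqrt{|\alpha|}$. We claim that
\begin{gather}
\sup(|\psi|+|\dot\psi|)\le e^{CM},\qquad e^{-CM}\le(1+|\eta|)\psi(0)\le e^{CM},\label{E1}\\
\eta^-\le CM,\qquad\alpha_*\ge-CM.\label{E2}
\end{gather}
With $y=\dot j-bj$ we have $\dot j=y+bj$ and $\dot y=(\alpha-b^2)j-by$. The system for $(j,y/M)$ has coefficients $O(M)$, so $|j|+|\dot j|\le e^{CM}(1+|\eta|)$. Treating the terms containing $j$ as sources gives
\[
j(t)=1+\eta\int_0^te^{-\int_0^sb}\,ds+O(e^{CM}\|j\|_{L^2}),
\]
whence $\|j\|_{L^2}\ge e^{-CM}(1+|\eta|)$. This proves \eqref{E1}. For \eqref{E2}, insert $h=(1-Mt)^+$ and $h=\sin\pi t$ into the inequality $q(h)+\alpha_*\int h^2\ge0$, and use $\alpha_*\le M^2$.

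Finally, $\sup_\alpha n_1(\alpha)e^{CM}\le Ce^{C\|G\|}$. So the quantity averaged in \eqref{Q} is at most $Ce^{C\|G\|}(1+\eta^+)$, which is integrable by Lemma~\ref{lem:dist}.
\end{proof}

\section{Statistics for the environment of a typical point}\label{sec:env}

The past of the flow enters \eqref{Q} only through $H$. In this section the base point in \eqref{H} is called $x$, its gradient is called $\xi$, and $\gamma,J$ are as in \eqref{jacobi}. Define
\[
K=\sup_{z\ne0}z^{-4}\bigl(H(z)+H(-z)-\xi z^2\bigr)^+.
\]

\begin{theorem}\label{th:env}
We have $\<\sqrt K\,e^{-\xi^-}\><\infty$. Moreover, almost surely there are numbers $H_3,H_4$ such that
\begin{equation}\label{peano}
H(z)=\tfrac12\xi z^2+H_3z^3+H_4z^4+o(z^4)\qquad\text{as }z\to0.
\end{equation}
\end{theorem}

\begin{remark}
The moment bound takes the place of the assumptions on preshocks made in earlier work. The expansion \eqref{peano} is related to the piecewise smoothness obtained in \cite{EKMS00} from Pesin theory under nondegeneracy conditions. Our proof does not use that result.
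\end{remark}

\subsection{Moments of the compression}

The number $J(-n)$ is the factor by which a fluid element has been compressed during the last $n$ units of time.

\begin{lemma}\label{lem:cube}
For $n\ge0$ we have $\<J(-n)^3e^{-\xi^-}\>\le Ce^{-\lambda n}$. For $1\le m\le n$ we have $\<J(-n)^3/J(-m)^2\>\le Ce^{-\lambda n}$.
\end{lemma}

\begin{proof}
Let $\mathbb E_\eta$ denote expectation for the diffusion \eqref{ricc} started at $\eta$, and let $T$ be its blow-up time. Apply Lemma~\ref{lem:lagr} over a time $l\ge1$ and discard the minimality condition. For $g\ge0$ we get
\[
\<J(-l)^3g(\xi)\>\le\int_\R Q(\eta)\,\mathbb E_\eta\bigl[j(l)^{-2}g(\xi_l);\,l<T\bigr]\,d\eta.
\]
For fixed $w$, the map $\eta\mapsto\xi_l$ has derivative exactly $j(l)^{-2}$. Its range consists of the values from which \eqref{ricc} can be solved backward to time $0$. Changing variables and reversing time,
\begin{equation}\label{liou}
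\<J(-l)^3g(\xi)\>\le\|Q\|_\infty\int_\R g(y)\,p_l(-y)\,dy.
\end{equation}
The choice $g(y)=e^{-y^-}$ and Lemma~\ref{lem:ricc}(b) give the first bound.

For the second, write the quantity as $(J(-n)/J(-m))^3J(-m)$ and apply Lemma~\ref{lem:lagr} on $[-m,0]$. The last factor cancels the Jacobian. The ratio depends only on the starting point and on the force before time $-m$. By stationarity, the average is at most $\<J(m-n)^3p_m(\xi)\>$. If $m=n$, this is at most $Ce^{-\lambda n}$. If $m<n$, then \eqref{liou} bounds it by $C\int_\R p_m(y)p_{n-m}(-y)\,dy\le Ce^{-\lambda n}$.
\end{proof}

Multiply these bounds by $e^{\lambda n/2}$ and sum over $m$ and $n$. It follows that almost surely, with a random constant $C$,
\begin{equation}\label{as}
J(-n)^3\le Ce^{-\lambda n/2}J(-m)^2\qquad(0\le m\le n).
\end{equation}
In particular $J(-n)$ decays exponentially. By the Borel--Cantelli lemma we also have $L_n=e^{o(n)}$ almost surely.

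\subsection{Fourth-order regularity}

\begin{proof}[Proof of the moment bound in Theorem~\ref{th:env}]
Use $\gamma\pm zJ$ as competitors in (P2) on $[-n,0]$ and add the two inequalities. By \eqref{jacobi}, the terms of the action that are quadratic in $z$ add up to
\[
z^2\int_{-n}^0(\dot J^2\,dt+J^2\,dw)=z^2\bigl(\xi-J(-n)\dot J(-n)\bigr).
\]
The function $\phi(\cdot,-n)$ has Lipschitz constant at most $C\Gamma_n^2$. Hence, by \eqref{as}, all contributions from time $-n$ vanish as $n\to\infty$. We obtain $H(z)+H(-z)-\xi z^2\le\sum_n|R_n|$, where
\[
R_n=\int_{\Delta_n}\bigl[F(\gamma+zJ,dt)+F(\gamma-zJ,dt)-2F(\gamma,dt)-z^2J^2F_{xx}(\gamma,dt)\bigr].
\]
Put $s=|z|J(-n)$. Taylor's formula at orders four and two, together with \eqref{ibp} and Lemma~\ref{lem:dist}, gives
\[
|R_n|\le L_n(1+s)\min(s^4,s^2)\le2L_ns^4.
\]
Thus $\sqrt K\le\sum_nL_nJ(-n)^2$. By H\"older's inequality and Lemma~\ref{lem:cube},
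\[
\<\sqrt K\,e^{-\xi^-}\>\le\sum_n\<L_n^3e^{-\xi^-}\>^{1/3}\<J(-n)^3e^{-\xi^-}\>^{2/3}\le C\sum_ne^{-2\lambda n/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{peano}]
In this proof, constants and the factors $e^{o(n)}$ may depend on the force and on $x$, but not on the small number $z\ne0$. Let $h=\gamma_{x+z,0}-\gamma$. Then $h/z\to J$ in $C^1$ on bounded time intervals.

Each increasing map $x\mapsto\gamma_{x,0}(-n)$ defines a measure of mass $2\pi$ on $\T$. The sum of these measures with weights $(1+n)^{-2}$ is finite, so it has a finite derivative at almost every $x$. At such a point, $|h(-n)|\le C(1+n)^2|z|$ for all $n$.

By (P3), $h$ has no zeros. It solves the linear equation in \eqref{jacobi} with $dw$ replaced by $\int_0^1F_{xx}(\gamma+\theta h,dt)\,d\theta$, and $\dot h(0)/h(0)\to\xi$. The proof of Lemma~\ref{lem:dist} therefore applies to $|h|$ and gives
\begin{equation}\label{hbound}
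\|h\|_n\le e^{o(n)}|z|.
\end{equation}

Let $dN=F_x(\gamma+h,dt)-F_x(\gamma,dt)-hF_{xx}(\gamma,dt)$. The Wronskian $\mathcal W=J\dot h-\dot Jh$ satisfies $d\mathcal W=J\,dN$, and it vanishes at $-\infty$ by \eqref{as} and \eqref{hbound}. Consequently
\[
\mathcal W(s)=\int_{-\infty}^sJ\,dN,\qquad
\hat h(s):=h(s)-zJ(s)=-J(s)\int_s^0\frac{\mathcal W}{J^2}\,dt.
\]
By Taylor's formula and \eqref{ibp}, $|\mathcal W|\le z^2\sum_{l\ge m}e^{o(l)}J(-l)$ on $\Delta_m$. By dominated convergence, $\mathcal W/z^2$ converges locally uniformly as $z\to0$. Hence $\hat h/z^2$ converges locally in $C^1$. Furthermore,
\begin{equation}\label{hhat}
J(-n)\|\hat h\|_n\le z^2e^{o(n)}\sum_{m\le n}\sum_{l\ge m}e^{o(l)}\frac{J(-n)^2J(-l)}{J(-m)^2}\le Cz^2e^{-\lambda n/4}.
\end{equation}
The last step uses \eqref{as}, which bounds the fraction by
\[
\Bigl(\frac{J(-n)^3}{J(-m)^2}\Bigr)^{2/3}\Bigl(\frac{J(-l)^3}{J(-m)^2}\Bigr)^{1/3}\le Ce^{-\lambda(2n+l)/6}.
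\]

Now $\mathcal W(0)=u(x+z,0)-u(x,0)-\xi z$. Expanding $dN$ further and using $h^2=z^2J^2+\hat h(h+zJ)$, we get
\begin{align*}
\mathcal W(0)={}&\frac{z^2}2\int_{-\infty}^0J^3F_{xxx}(\gamma,dt)+\frac12\int_{-\infty}^0J\hat h\,(h+zJ)F_{xxx}(\gamma,dt)\\
&+\frac16\int_{-\infty}^0Jh^3F_{xxxx}(\gamma,dt)+O(z^4).
\end{align*}
After division by $z^3$, the second and third terms converge as $z\to0$. Indeed, the contribution of each $\Delta_n$ converges, and \eqref{as}--\eqref{hhat} give a summable majorant. So $u(x+z,0)$ is a cubic polynomial in $z$ up to $o(z^3)$. Integration in $z$ gives \eqref{peano}.
\end{proof}

\section{The left tail}

We return to \eqref{Q}. The gradient in Theorem~\ref{th:env} is now called $\eta$.

\subsection{Normal form of the action}

By \eqref{peano}, $\A_{\alpha_*,\beta}$ has a fourth-order expansion at $0\in\V$. Its cubic term, evaluated at $\psi_*$, is affine in $\beta$ with slope
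\[
m_*=\tfrac16\int\psi_*^3\,dt\ge\tfrac16.
\]
Let $\beta_*$ be the value of $\beta$ at which it vanishes, and put $\A_*=\A_{\alpha_*,\beta_*}$. Then
\[
\A_*(h)=\tfrac12q_*(h)+\mathcal C(h)+\mathcal D(h)+o(\|h\|^4).
\]
Here $q_*(h)=q(h)+\alpha_*\int h^2$, and $\mathcal C$ and $\mathcal D$ are continuous cubic and quartic forms with $\mathcal C(\psi_*)=0$. The form $q_*$ is nonnegative with kernel $\R\psi_*$. It is a compact perturbation of $\|h\|^2$, so it is coercive on $\V_\perp=\{v\in\V:\int v\psi_*=0\}$. Define
\[
d_*=\mathcal D(\psi_*)+\min_{v\in\V_\perp}\bigl\{\tfrac12q_*(v)+\mathcal C'(\psi_*)v\bigr\},
\]
where $\mathcal C'$ is the derivative of $\mathcal C$, and let $v_*$ be the minimizer.

Every $h\in\V$ can be written uniquely as $h=z\psi_*+z^2v_*+v$ with $v\in\V_\perp$. As $(h,\eps,\delta)\to0$,
\begin{equation}\label{normal}
\A_{\alpha_*+\eps,\beta_*+\delta}(h)=\tfrac12\eps z^2+m_*\delta z^3+d_*z^4+\tfrac12q_*(v)+o(z^4+\|v\|^2).
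\end{equation}
To check this, put $\tilde v=z^2v_*+v$. Then
\begin{gather*}
\mathcal C(h)=z^2\mathcal C'(\psi_*)\tilde v+O(\|h\|\,\|\tilde v\|^2),\qquad
\mathcal D(h)=z^4\mathcal D(\psi_*)+O(\|h\|^3\|\tilde v\|),\\
\int\chi(h)=\tfrac12z^2+O(z^4+\|\tilde v\|^2),\qquad
\int\omega(h)=m_*z^3+O(z^4+\|\tilde v\|^2).
\end{gather*}
Completing the square in $\tilde v$ gives \eqref{normal}.

\begin{theorem}\label{th:left}
As $\xi\to-\infty$, the right-hand side of \eqref{Q} is asymptotic to $C_-|\xi|^{-7/2}$, where
\begin{equation}\label{Cminus}
C_-=\Bigl\<n_1(\alpha_*)\,n_2(\beta_*)\,\frac{\dot\psi_*(1)^4}{\psi_*(0)}\,\frac{2\sqrt{2d_*}}{m_*}\,1_{\{\A_*\ge0\}}\Bigr\>\in(0,\infty).
\end{equation}
\end{theorem}

Note that $d_*\ge0$ on the event $\{\A_*\ge0\}$, by \eqref{normal}. The proof occupies the next three subsections. We write $\alpha=\alpha(\xi)=\alpha_*+\eps$.

\subsection{An integrable majorant}

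\begin{lemma}\label{lem:dom}
For $\xi\le-1$, the interval $I(\alpha)$ is bounded, and the quantity averaged in \eqref{Q} is at most
\[
C|\xi|^{-7/2}e^{C\|G\|}\bigl(1+\eta^++\sqrt K\,e^{-\eta^-}\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{E2}, the estimates \eqref{E1} hold with the same $M$ for all parameter values in $[\alpha_*,\alpha]$. Since $\psi(1)=\dot\psi(1)/\xi$, integrating \eqref{dalpha} gives
\begin{equation}\label{eps}
\eps\le\frac{e^{CM}}{|\xi|},\qquad\text{and also}\qquad\frac{\psi(1)^3}{\psi(0)}\le\frac{e^{CM}(1+|\eta|)}{|\xi|^3}.
\end{equation}
Let $\beta<\beta'$ belong to $I(\alpha)$, and let $z>0$. Add the inequalities $\A_{\alpha,\beta}(z\psi_*)\ge0$ and $\A_{\alpha,\beta'}(-z\psi_*)\ge0$. The cubic terms of $H$ and $G$ cancel. With $K_1=1+K\psi_*(0)^4$, we find
\[
(\beta'-\beta)\int\omega(z\psi_*)\,dt\le\eps z^2+e^{CM}K_1z^4.
\]
Choose $z=(K_1|\xi|)^{-1/2}/\sup\psi_*$. Then $z\psi_*\le1$, so the integral is at least $cz^3$. Therefore
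\[
|I(\alpha)|\le e^{CM}\bigl(1+\sqrt K\,\psi_*(0)^2\bigr)|\xi|^{-1/2}.
\]
By \eqref{eps} and \eqref{E1}, the quantity averaged in \eqref{Q} is at most
\[
n_1(\alpha)\,e^{CM}\bigl(1+|\eta|+\sqrt K\bigr)|\xi|^{-7/2}.
\]
It remains to use $e^{\eta^-}\le e^{CM}$ and $n_1(\alpha)e^{CM}\le Ce^{C\|G\|}$.
\end{proof}

\subsection{The exponent $7/2$}

We first show that the degenerate minimizer has no distant competitor of equal action. This is what rules out any effect of collisions at leading order.

\begin{lemma}\label{lem:ties}
Almost surely on $\{\A_*\ge0\}$, the following holds. If $(\alpha_n,\beta_n)\to(\alpha_*,\beta_*)$ and $\limsup\A_{\alpha_n,\beta_n}(h_n)\le0$, then $h_n\to0$ in $\V$.
\end{lemma}

\begin{proof}
Condition on $H$ and on the even part of $G$. This fixes $\alpha_*$ and $\psi_*$. Choose a nonzero polynomial $\ell$ of degree at most two with $\int\ell=\int\ell\psi_*^3=0$. The Gaussian variable $\theta=\int\ell\,d\bar w/\int\ell^2$ is a function of the odd part of $G$. Regression gives
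\[
G(z,t)=\theta\,\omega(z)\int_0^t\ell\,ds+G^\circ(z,t),
\]
with $G^\circ$ independent of $\theta$. Condition also on $G^\circ$. The action then depends on $\theta$ only through the term $\theta\int\ell\,\omega(h)\,dt$, and $\beta_*$ does not depend on $\theta$ because $\int\ell\psi_*^3=0$.

The set of $\theta$ for which $\A_*\ge0$ is thus an interval. Almost surely on $\{\A_*\ge0\}$, $\theta$ lies in its interior. Suppose then that $\A_*(h)=0$. As a function of $\theta$, $\A_*(h)$ is affine, nonnegative on the interval, and zero at an interior point. So it vanishes identically, and $h$ is a minimizer for two different values of $\theta$. Subtracting the two first variations along test functions supported in $(0,1)$ gives $\ell(t)\,\omega'(h(t))=0$. The zeros of $\ell$ and $\omega'$ are isolated and $h(1)=0$, so $h=0$. Hence $\A_*>0$ on $\V\setminus\{0\}$.

In \eqref{A}, the terms other than $\frac12\|h\|^2$ grow at most linearly in $\|h\|$ and are weakly continuous. So $(h_n)$ is bounded, and every weak limit point $h$ satisfies $\A_*(h)\le0$. Thus $h_n\to0$ weakly. Then $\frac12\|h_n\|^2=\A_{\alpha_n,\beta_n}(h_n)+o(1)$, which gives strong convergence.
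\end{proof}

\begin{lemma}\label{lem:int}
Almost surely, the following holds as $\eps\downarrow0$. If $\A_*$ takes a negative value, then $I(\alpha_*+\eps)$ is eventually empty. Otherwise its endpoints are $\beta_*\pm\sqrt{2d_*\eps}/m_*+o(\sqrt\eps)$.
\end{lemma}

\begin{proof}
The compact intervals $I(\alpha_*+\eps)$ decrease to $I(\alpha_*)$, and $I(\alpha_*)\subset\{\beta_*\}$ because the cubic term must vanish at $\psi_*$. This proves the first assertion. In the second case, the intervals contain $\beta_*$ and shrink to it.

Let $d>d_*$ and $\beta_*+\delta\in I(\alpha_*+\eps)$. In \eqref{normal} take $v=0$ and $z=-m_*\delta/2d$. For small $\eps$,
\[
0\le\tfrac12\eps z^2+m_*\delta z^3+dz^4=z^2\Bigl(\frac\eps2-\frac{m_*^2\delta^2}{4d}\Bigr).
\]
Hence $m_*^2\delta^2\le2d\eps$. This completes the proof if $d_*=0$.

Conversely, let $0<d<d_*$ and $m_*^2\delta^2\le2d\eps$. Then $\frac12\eps z^2+m_*\delta z^3+dz^4\ge0$ for all $z$. By \eqref{normal}, for small $\eps$ the action is nonnegative on a ball about $0$ whose radius does not depend on $\eps$ or $\delta$. By Lemma~\ref{lem:ties}, for small $\eps$ it cannot be negative outside that ball. So $\beta_*+\delta\in I(\alpha_*+\eps)$.
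\end{proof}

As $\xi\to-\infty$ we have $\psi\to\psi_*$ in $C^1$. Hence $|\xi|\psi(1)\to|\dot\psi_*(1)|$ and, by \eqref{dalpha},
\begin{equation}\label{epslim}
|\xi|\,\eps\to\dot\psi_*(1)^2.
\end{equation}
By Lemma~\ref{lem:int}, $|\xi|^{7/2}$ times the quantity averaged in \eqref{Q} converges almost surely to the quantity averaged in \eqref{Cminus}. The majorant in Lemma~\ref{lem:dom} is integrable, by Theorem~\ref{th:env} and the independence of $G$ and $H$. Dominated convergence now gives the limit \eqref{Cminus} and shows that it is finite.

\subsection{Positivity of the amplitude}

For $\tau>0$, the field $\tau u(x,\tau t)$ is the stationary solution for the coefficients $\tau^{3/2}\sigma_k$. This rescaling multiplies $C_-$ by $\tau^{5/2}$ and leaves $\chi$ and $\omega$ unchanged. In law, it replaces $(H,G)$ by $(\tau H,\tau^{3/2}G)$. So, given any $\rho>0$, we may assume by \eqref{peano} that the following event has positive probability:
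\begin{gather*}
\|G\|+|\eta|+|H_3|\le\rho,\qquad|H(z)|\le\rho z^2\quad(z\in\R),\\
|H(z)-\tfrac12\eta z^2-H_3z^3|\le\rho z^4\quad(|z|\le1).
\end{gather*}
It suffices to show that $\A_*\ge0$ and $d_*>0$ on this event when $\rho$ is small. Constants in this subsection depend only on $\chi$ and $\omega$.

As $\rho\to0$, the form $q$ tends to $\|h\|^2$ in norm. So $\alpha_*\to-\pi^2/4$, $\psi_*\to\sqrt2\cos(\pi t/2)$ in $\V$, $\beta_*=O(\rho)$, and $q_*\ge c\|v\|^2$ on $\V_\perp$. Write $h=z\psi_*+v$ with $v\in\V_\perp$, and define $\mathcal R$ by
\[
\A_*(h)=\tfrac12q_*(v)+|\alpha_*|\int\bigl(\tfrac12h^2-\chi(h)\bigr)dt+\mathcal R(h).
\]
Put $\mathcal N=\|v\|^2+\min(\|h\|^2,\|h\|^4)$. For a small fixed $c_1$, either $\|v\|\ge c_1\|h\|$, or $|h|\ge c\|h\|$ on $[0,\frac12]$. In both cases, by \eqref{chi}, the first two terms add up to at least $c\mathcal N$.

From \eqref{A} we have $|\mathcal R(h)|\le C\rho\|h\|^2$ for all $h$. For $\|h\|\le1$ we have $\mathcal R(h)=\mathcal C(h)+O(\rho\|h\|^4)$, and $\mathcal C(\psi_*)=0$ implies $|\mathcal C(h)|\le C\rho\|v\|\,\|h\|^2$. Hence $|\mathcal R|\le C\rho\,\mathcal N$ on $\V$.

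For small $\rho$ it follows that $\A_*(h)\ge c\min(\|h\|^2,\|h\|^4)$. Thus $\A_*\ge0$, and $d_*>0$ by \eqref{normal}. Theorem~\ref{th:left} is proved. \qed

\subsection{The preshock picture}

\begin{proof}[Proof of Theorem~\ref{shape}]
By stationarity, take $t=1$. On $S$, with $x=X(1)$, property (P2) and \eqref{A0} give
\begin{equation}\label{prof}
\Phi_\xi(y)=\xi^2\min_{h\in\V}\A(h+Yt),\qquad Y=|\xi|^{-3/2}y.
\end{equation}
Fix $(H,G)$ such that $\A_*\ge0$, $d_*>0$ and Lemma~\ref{lem:ties} holds. Put $\beta=\beta_*+U\sqrt{2d_*\eps}/m_*$, and let $\xi\to-\infty$ with $U$ and $y$ bounded.

We have $\A(h+Yt)=\A(h)+O(|Y|(1+\|h\|))$. Comparison with $h=0$ and Lemma~\ref{lem:ties} show that the minimizers in \eqref{prof} tend to $0$. Integration by parts in the equation for $\psi_*$ gives
\[
\int\bigl(\dot\psi_*+\alpha_*t\psi_*-b\psi_*-tb\dot\psi_*\bigr)dt=\dot\psi_*(1).
\]
So for small $h=z\psi_*+z^2v_*+v$,
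\[
\A(h+Yt)-\A(h)=Yz\dot\psi_*(1)+|Y|\,O\bigl(\|v\|+z^2+\eps|z|+|Y|\bigr).
\]
Set $\zeta=|\xi|^{1/2}|\dot\psi_*(1)|\,z$ and $\kappa=d_*/\dot\psi_*(1)^4$. By \eqref{normal} and \eqref{epslim},
\[
\xi^2\A(h+Yt)=\tfrac12\zeta^2+U\sqrt{2\kappa}\,\zeta^3+\kappa\zeta^4-y\zeta+\tfrac12\xi^2q_*(v)+o\bigl(1+\zeta^4+\xi^2\|v\|^2\bigr).
\]
Minimizing gives $\Phi_\xi\to\Phi$ locally uniformly.

Now insert a bounded continuous functional of $\Phi_\xi$ under the $\beta$-integral in \eqref{Q}. By Lemma~\ref{lem:int}, this integral becomes in the limit a uniform average over $U\in[-1,1]$. Lemma~\ref{lem:dom} justifies dominated convergence. Integrating over $\xi<-r$ proves the convergence in law, with $\kappa$ distributed according to the normalized weight in \eqref{Cminus}.

Finally, $\Phi'$ has a jump exactly when the quartic is not convex. Its second derivative is $1+6U\sqrt{2\kappa}\,\zeta+12\kappa\zeta^2$, which takes negative values exactly when $U^2>2/3$.
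\end{proof}

\section{The right tail}

\subsection{A differential inequality}

With $\mathbb E_\eta$ and $T$ as in the proof of Lemma~\ref{lem:cube}, define
\[
P_tg(\eta)=\mathbb E_\eta[j(t)g(\xi_t);\,t<T],\qquad\mathcal Lg=B_1g''-\xi^2g'+\xi g.
\]
Let $g\ge0$ be smooth and compactly supported. Lemma~\ref{lem:lagr} gives $\int_\R gQ\le\int_\R(P_tg)Q$, and It\^o's formula gives $P_tg-g=\int_0^tP_s\mathcal Lg\,ds$. For $s\le1$ we have $|P_s\mathcal Lg(\eta)|\le C_g(1+\eta^+)$. Dividing by $t$ and letting $t\to0$, we obtain
\begin{equation}\label{sub}
B_1Q''+(\xi^2Q)'+\xi Q\ge0
\end{equation}
in the sense of distributions. This is \eqref{master} with $\mathcal F$ a nonpositive measure. Since $Q$ is bounded, $B_1Q'+\xi^2Q$ has locally bounded variation, so $Q$ has a locally Lipschitz version. By continuity, Theorem~\ref{th:left} gives the first line of \eqref{tails} for this version.

The next step is a form of the realizability argument of \cite{EV}. Let $\mu(\xi)=e^{-\xi^3/3B_1}$, and write $Q=\xi\mu R$ on $(0,\infty)$. Then \eqref{sub} says that $\xi^2\mu R'$ is nondecreasing. If this function were positive somewhere, we would have $R'\ge c\xi^{-2}/\mu$ for large $\xi$, and hence $Q\ge c\xi^{-3}$. That contradicts $\<(\xi^+)^2\><\infty$. So $R$ is nonincreasing and has a finite limit $C_+\ge0$.

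\subsection{Positivity of the amplitude}

It remains to show that absorption by shocks does not make $C_+$ vanish. Call a functional of $w$ increasing if it does not decrease when a nondecreasing continuous function is added to $w$. Two square-integrable increasing functionals of a Wiener process are nonnegatively correlated \cite{Bar}. This follows by conditioning on dyadic increments, applying Harris's inequality, and passing to the limit.

By Lemma~\ref{lem:lagr} with $t=1$,
\[
\mathrm{Prob}(\xi>r)=\<Z\,1_{\{\A\ge0\text{ on }\V\}}\>,\qquad Z=j(1)\,1_{\{T>1,\ \xi_1>r\}}.
\]
Regression on the whole path $w$ gives $\hat F(z,t)=\chi(z)w(t)+\hat F^\circ(z,t)$, with $\hat F^\circ$ independent of $w$. Condition on $H$ and $\hat F^\circ$. The indicator of $\{\A\ge0\}$ is increasing in $w$ because $\chi\ge0$. The variable $Z$ is increasing by the comparison principle for \eqref{ricc}, since $j(1)=\exp\int\xi_t\,dt$. Therefore
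\[
\mathrm{Prob}(\xi>r)\ge\bigl\<P_11_{(r,\infty)}(\eta)\,1_{\{\A\ge0\}}\bigr\>\ge c\,P_11_{(r,\infty)}(\eta_0).
\]
In the last step we used that $P_11_{(r,\infty)}$ is nondecreasing, again by comparison. The number $\eta_0$ is chosen so that $\{\A\ge0,\ \eta\ge\eta_0\}$ has positive probability, which is possible because $\<j(1)1_S\>=1$.

Choose a continuous $g\ge0$ with compact support in $(-\infty,\eta_0)$ and $\int_\R g\mu=1$. A one-dimensional diffusion killed at explosion is symmetric with respect to its speed measure \cite{IM}, here $\mu(\xi)\,d\xi$. The weight $\exp\int\xi_t\,dt$ is invariant under time reversal, so $P_1$ is symmetric too. Hence
\[
P_11_{(r,\infty)}(\eta_0)\ge\int_\R g\,(P_11_{(r,\infty)})\,\mu\,d\xi=\int_r^\infty(P_1g)\,\mu\,d\xi.
\]
Write $j=j_0+\eta j_1$, where $j_0$ and $j_1$ have initial data $(1,0)$ and $(0,1)$. If $j_1>0$ on $(0,1]$, then $j>0$ on $[0,1]$ for large $\eta$. Fatou's lemma gives
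\[
\liminf_{\eta\to\infty}\frac{P_1g(\eta)}\eta\ge\mathbb E\Bigl[j_1(1)\,g\Bigl(\frac{\dot j_1(1)}{j_1(1)}\Bigr);\ j_1>0\text{ on }(0,1]\Bigr].
\]
The right-hand side is positive. Indeed, for each bridge $b$, the ratio $\dot j_1(1)/j_1(1)$ runs continuously through $\R$ as $\alpha$ runs through the half-line on which $j_1>0$ on $(0,1]$.

We conclude that $\int_r^\infty\xi\mu R\,d\xi\ge c\int_r^\infty\xi\mu\,d\xi$ for large $r$. Thus $C_+>0$, and the proof of Theorem~\ref{main} is complete. \qed

\section{Conclusions}

Both tails in \eqref{tails} hold at statistical steady state for every nonzero smooth homogeneous Gaussian force on the circle. They come from two properties of the condition that a characteristic has not been absorbed. Its convexity in the noise leads to the exponent $7/2$ and to the uniform parameter $U$ in the local profile. Its monotonicity in the noise preserves the prefactor $\xi$ of the right tail. The infinite past is controlled through the third moment of the compression, for which the Riccati flow supplies an exact change of variables.

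The results concern the gradient of the inviscid solution. We have not proved that the gradient PDF at viscosity $\nu>0$ converges to $Q$ as $\nu\to0$, as is argued in \cite{EV} by matched asymptotics. The problem on the whole line and its multidimensional version are also not covered.

\end{document}
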